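# Compressive sensing off the grid at on-grid rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sums of $s$ complex exponentials on $n$ time points, with arbitrary real frequencies and no separation condition. We prove that their leverage scores obey the arcsine law. As consequences, $O(s\log(2s)\log n)$ random samples give a restricted isometry for all oversampled Fourier frames at once, and $O(s\log n)$ samples suffice for robust recovery at fixed accuracy. The latter bound is optimal for $s\le n^{0.99}$. In every fixed dimension, and allowing damping, we also prove uniform stable recovery by a semidefinite program with no incoherence assumption. Finally, we give an algorithm that reaches accuracy $\delta$ in time $s\,\mathrm{polylog}(n/\delta)$.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and $[n]=\{0,\dots,n-1\}$, with $n\ge3$. Unmarked norms are Euclidean. For $s\le n$, let

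$$
\mathcal E_s=\Big\{f\in\mathbb C^{[n]}: f(t)=\sum_{j=1}^s c_je(\theta_jt),\ c_j\in\mathbb C,\ \theta_j\in\mathbb R\Big\}.
$$

This set contains the $s$-sparse vectors of every oversampled Fourier frame $D\in\mathbb C^{n\times N}$. A restricted isometry on $\mathcal E_s$ therefore has the $D$-RIP of [CENR] at every redundancy $N/n$.

Krahmer, Needell and Ward [KNW] proved the $D$-RIP from $O(s\eta_D^2\log^3(s\eta_D^2)\log N)$ structured samples, where

$$
\eta_D=\sup\{\|D^*f\|_1/\sqrt s:\ f=Dx,\ \|x\|_0\le s,\ \|f\|=1\}.
$$

Their main example was the oversampled Fourier frame. Their estimate for it depends on $N-n$ and gives nothing even at redundancy two. They conjectured that only $N/n$ should matter. We show that this fails for uniform sampling. With the right sampling density, even the dependence on $N/n$ disappears.

### Best previous results

- **On the grid.** Burstein, Iosevich and Krause [BIK], improving [Bo, HR], proved the RIP for the ordinary discrete Fourier transform (DFT) with $O(s\log(2s)\log(2en/s))$ rows.
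- **Arbitrary frequencies.** Chen, Kane, Price and Song [CKPS] introduced robust interpolation without a frequency gap. For bandwidth $F$, Cai, Chen, Shao and Wang [CCSW] recently obtained a restricted isometry and a recovery algorithm with $s\log^{O(1)}(sF)$ samples. The lower bound is $\Omega(s\log F)$. Their algorithm runs in nearly linear time at fixed accuracy, using approximations with $\widetilde O(s/\delta^2)$ terms at relative error $\delta$. For polylogarithmic dependence on $1/\delta$, the best bounds I know are $\widetilde O(s^4)$ samples and $\widetilde O(s^{4\omega})$ time [SSWZ], where $\omega$ is the matrix multiplication exponent.
- **Leverage scores.** On $[0,1]$, the known bound is $|f(t)|^2\le C\min\{s^2,s/(t(1-t))\}\|f\|_{L^2}^2$ [Er, EMM]. The factor on the right integrates to order $s\log(2s)$.
- **Convex recovery.** The guarantees for recovery from point samples assume frequency separation [TBSR] or incoherence [CC]. Guarantees without these assumptions are known for Gaussian measurements [CQXY].

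### New results

Given a positive probability vector $\rho$, draw $t_1,\dots,t_m$ independently from $\rho$ and set

$$
(Ah)_i=h(t_i)/\sqrt{m\rho(t_i)}.
$$

Let $\lambda(t)=\min(t+1,n-t)$. Throughout, $\varepsilon,\delta,\gamma\in(0,1/2]$.

**Theorem 1 (arcsine law and restricted isometry).** Let $\rho(t)\propto\lambda(t)^{-1/2}$.

(a) Every $f\in\mathcal E_s$ satisfies $|f(t)|^2\le Cs\rho(t)\|f\|^2$.

(b) If $m\ge C_\varepsilon s(\log(2s)\log n+\log(1/\gamma))$, then with probability at least $1-\gamma$,

$$
(1-\varepsilon)\|f\|^2\le\|Af\|^2\le(1+\varepsilon)\|f\|^2\qquad\text{for all }f\in\mathcal E_s.
$$

(c) There is an absolute constant $C_0$ with the following property. Suppose that, whenever $k\le C_0s$ and $k\le M\le n$, some $\Lambda k$ or fewer rescaled rows of the $M$-point DFT have the RIP of order $k$ with constant $1/4$. Then there are $O(\Lambda s)$ points $t_i$ and weights $a_i\ge0$ with $\sum_i a_i|f(t_i)|^2\asymp\|f\|^2$ on $\mathcal E_s$.

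For $s\le n^{0.99}$, part (b) matches the best bound known on the grid. I do not determine whether its factor $\log(2s)$ is necessary. By (c), any improvement on the grid transfers to arbitrary frequencies.

Next, suppose that we can query $y=f+\xi$, where the noise $\xi$ is arbitrary but fixed before sampling. The goal is an estimate $\tilde f$ with

$$
\|\tilde f-f\|\le C\|\xi\|+\delta\|f\|. \tag{1}
$$

**Theorem 2 (optimal sample complexity).** For $f\in\mathcal E_s$, a nonadaptive algorithm achieves (1) with probability $0.99$, using $O(\delta^{-4}s\log n)$ samples and $O_\delta(n\log^2n)$ time.

Conversely, fix any constant in (1), let $\delta\le1/4$, and let $n/s$ be sufficiently large. Every nonadaptive algorithm with this guarantee needs $\Omega(s\log(n/s))$ samples.

The remaining theorems concern a larger class in any fixed dimension $d$. Their constants may depend on $d$. For $s\le n^d$, let $\mathcal R_s$ consist of the restrictions to $[n]^d$ of functions on $\mathbb N_0^d$ whose translates span a space of dimension at most $s$. This includes all sums $\sum_{j\le s}c_jz_j^t$ with $z_j\in\mathbb C^d$. For $d=1$ it includes all linear recurrence sequences of order $s$.

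Put $q=\lfloor n/3\rfloor$ and $\varpi(u)=\prod_i(u_i+1)^{-1/4}$. Define the weighted Hankel matrix

$$
H(h)=\big(\varpi(u)\varpi(v)h(u+v)\big)_{u,v\in[q+1]^d}.
$$

Let $\mathcal Hh$ be the direct sum of these matrices over the $2^d$ coordinate reflections of $h$. We write $\|\cdot\|_*$ for the nuclear norm.

**Theorem 3 (convex recovery without separation).** Let $\rho(t)\propto\prod_i\lambda(t_i)^{-1}$, and suppose that

$$
m\ge Cs(\log n)^d\big(\log(2s\log n)\log n+\log(1/\gamma)\big).
$$

With probability at least $1-\gamma$, the following holds for all $f\in\mathbb C^{[n]^d}$ and all $y,\nu$ with $\|Af-y\|\le\nu$. Every solution $f^\sharp$ of

$$
\min_g\|\mathcal Hg\|_*\quad\text{subject to}\quad\|Ag-y\|\le\nu
$$

satisfies

$$
\|f^\sharp-f\|\le8\nu+\tau(f)/\sqrt s.
$$

Here $\tau(f)$ is the sum of the singular values of $\mathcal Hf$ after the largest $2^ds$. It vanishes for $f\in\mathcal R_s$.

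Recovery is thus exact on the model class in the absence of noise. By contrast, the error term $\|D^*f-(D^*f)_s\|_1/\sqrt s$ in [KNW] need not vanish for sparse signals.

**Theorem 4 (high precision in nearly linear time).** For $f\in\mathcal R_s$, an algorithm achieves (1) with probability at least $1-\gamma$, using $O(s\log^{O(d)}(n/(\delta\gamma)))$ samples and arithmetic operations. It outputs an exponential sum on each of $O(\log^dn)$ boxes partitioning $[n]^d$.

The outputs in Theorems 2 and 4 need not have $s$ terms. Approximate projection onto the model class gives such an output without further samples, but I claim no efficient algorithm for that step. Section 7 transfers the results to continuous time.

The main new ingredients are Proposition 6 and Lemma 9. The use of convolution to control Fourier $\ell^1$ norms has precedents in Hankel operator theory [Pe] and adaptive filtering [OHJN, Os]. A reduction to the discrete sparse Fourier transform, through a different expansion, appears in [CCSW].

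## 2. The main inequality

For a finitely supported function $h$ on $\mathbb Z^d$, define

$$
\hat h(\theta)=\sum_th(t)e(-\theta\cdot t),\qquad \|h\|_W=\int_{[0,1]^d}|\hat h|.
$$

Then $\|h\|_\infty\le\|h\|_W$ and $\|g*h\|_W\le\|g\|\|h\|$. If $h$ is supported in $[M]^d$, then on that box

$$
h(t)=\sum_{k\in[M]^d}c_ke(k\cdot t/M),\qquad \sum_k|c_k|\le8^d\|h\|_W. \tag{2}
$$

Indeed, in one variable Bernstein's inequality gives

$$
M^{-1}\sum_k|\hat h(k/M)|\le\|\hat h\|_{L^1}+M^{-1}\|\hat h'\|_{L^1}\le8\|h\|_W,
$$

and this can be applied in each variable.

### Blocks and windows

The *left blocks* are the nonempty sets

$$
Q=\{t\in[n]:x<t+1\le2x\},\qquad x=2^{-j-2}(n+1),\quad j\ge0.
$$

The *right blocks* are their reflections under $t\mapsto n-1-t$. If $n$ is odd, assign the midpoint only to the left block. The blocks then partition $[n]$.

Each block has $x\ge1/2$. Put $b=b_Q=\lceil4x/3\rceil$. Then $b\le q+1$, and $b\asymp x\asymp\lambda(t)$ on $Q$. For a left block define

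$$
w_Q(t)=\frac1b\sum_{\substack{u,v\in[b]\\u+v=t}}r^u,\qquad r=1-\frac1{2b}.
$$

Define the right windows by reflection.

For $t$ in a left block $Q$, this sum has $\min(t+1,2b-1-t)\ge b/2$ terms, each at least $1/2$. Also, $w_Q$ is supported in $[2b-1]\subset[n]$ and $w_Q(t)\le(t+1)/b$. Hence

$$
w_Q\ge\tfrac14\text{ on }Q,\qquad \sum_Qw_Q^2\asymp1\text{ on }[n]. \tag{3}
$$

### An annihilating polynomial

**Lemma 5.** For any $\theta_1,\dots,\theta_s\in\mathbb R$, there is a polynomial $P$ of degree less than $q$ such that $P(e(\theta_j))=0$ for every $j$, $|P|\le1$ on the unit disc, and

$$
\Delta(U):=\int_0^1\Big(1-\big|P\big((1-U^{-1})e(\theta)\big)\big|^2\Big)\,d\theta\le\frac{Cs}{\sqrt{qU}}
\qquad(1\le U\le4q).
$$

*Proof.* If $s>q/4$, take $P=0$. Otherwise let $a_\theta=(e(\theta t))_{t\in[q]}$, let $V$ be the span of the $a_{\theta_j}$, and set

$$
G(\theta)=q^{-1}\operatorname{dist}(a_\theta,V)^2.
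$$

This is a trigonometric polynomial of degree less than $q$, with $0\le G\le1$ and $G(\theta_j)=0$. Parseval's identity gives $\int_0^1(1-G)=\dim V/q\le s/q$.

By the Fejér–Riesz theorem, $G(\theta)=|P(e(\theta))|^2$ for a polynomial $P$ of degree less than $q$ with no zeros in the open disc. Thus $|P|\le1$ there, and $\psi=-\log|P|^2\ge0$ is the Poisson integral of $-\log G$.

For $|\zeta|\ge1$ and $0<r<1$,

$$
|re(\theta)-\zeta|^2-r|e(\theta)-\zeta|^2=(1-r)(|\zeta|^2-r)\ge0.
$$

Applying this to each zero of $P$ gives

$$
\psi(re(\theta))\le-\log G(\theta)+q\log(1/r). \tag{4}
$$

Consider the maximal dyadic intervals $I\subset[0,1)$ on which the mean of $1-G$ exceeds $1/4$. Their total length is at most $4s/q$. Each has a parent with mean at most $1/4$, so each contains a point $\theta_I$ with $G(\theta_I)\ge1/2$.

Apply (4) at $\theta_I$ with $r=1-|I|$. The Poisson kernel at this point is at least $c/|I|$ on $I$. Therefore

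$$
\int_I-\log G\le C|I|(1+q|I|). \tag{5}
$$

Outside these intervals, $G\ge3/4$ almost everywhere, and so $-\log G\le2(1-G)$.

On the circle of radius $1-1/U$, write $\psi=\psi_0+\sum_I\psi_I$. Here $\psi_I$ is the Poisson integral of $-\mathbf 1_I\log G$, and $\int\psi_0\le2s/q$.

If $|I|\le1/q$, then (5) gives $\int\psi_I\le C|I|$. If $|I|>1/q$, then at circular distance $a$ from $I$ it gives $\psi_I\le Cq|I|^2/(Ua^2)$. In both cases,

$$
\int_0^1\min(1,\psi_I)\le C|I|\big(1+\sqrt{q/U}\big).
$$

Finally, $1-|P|^2\le\min(1,\psi)\le\psi_0+\sum_I\min(1,\psi_I)$. Integration gives $\Delta(U)\le C(s/q)(1+\sqrt{q/U})$, which suffices because $U\le4q$. ∎

**Proposition 6.** Every $f\in\mathcal E_s$ satisfies

$$
\sum_Q\sqrt{nb_Q}\,\|w_Qf\|_W^2\le Cs\|f\|^2. \tag{6}
$$

*Proof.* By reflection it suffices to treat left blocks. Take $P(z)=\sum_up_uz^u$ from Lemma 5 for the frequencies of $f$. Fix a block with parameters $b,r$, put $\zeta=re(\theta)$, and define

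$$
K_\theta(z)=\sum_{u<b}(\bar\zeta z)^u,\qquad
R_\theta(z)=K_\theta(z)\big(1-\overline{P(\zeta)}P(z)\big)=\sum_{u=0}^{b+q-2}R_{\theta,u}z^u.
$$

The two polynomials agree at every $e(\theta_j)$. Consequently,

$$
b\,\widehat{w_Qf}(\theta)=\sum_uR_{\theta,u}\sum_{v<b}e(-v\theta)f(u+v). \tag{7}
$$

All indices here lie in $[n]$, since $u+v\le2b+q-3\le3q-1$.

Let $T(u)=\int_0^1|R_{\theta,u}|^2\,d\theta$. We bound its total mass and its tail.

On the unit circle, $|K_\theta(z)|\le2/|1-\bar\zeta z|$. The Poisson integral at $\zeta$ of $|1-\overline{P(\zeta)}P|^2$ is at most $1-2|P(\zeta)|^2+|P(\zeta)|^2$. Hence

$$
\sum_u|R_{\theta,u}|^2\le\frac{4(1-|P(\zeta)|^2)}{1-r^2}.
$$

Since $2b\le4q$, integration gives

$$
\sum_uT(u)\le8b\Delta(2b)\le Cs\sqrt{b/q}. \tag{8}
$$

For $u\ge b$ we have $R_{\theta,u}=-\overline{P(\zeta)}\sum_{v<b}\bar\zeta^vp_{u-v}$. Thus $T(u)\le\sum_{v<b}|p_{u-v}|^2$. Moreover, $\sum_u|p_u|^2\le1$ implies

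$$
\Delta(U)\ge\sum_u|p_u|^2\big(1-(1-1/U)^{2u}\big)\ge\tfrac12\sum_{u\ge U/2}|p_u|^2.
$$

For $2b\le U\le4q$, it follows that

$$
\sum_{u\ge U}T(u)\le2b\Delta(U)\le Cs\sqrt{b/q}\,\sqrt{b/U}.
$$

For $U>4q$ this tail vanishes. Summing over dyadic ranges and using (8), we obtain

$$
\sum_u(1+u/b)^{1/4}T(u)\le Cs\sqrt{b/q}.
$$

Now integrate the absolute value of (7). Cauchy–Schwarz in $(u,\theta)$ and Parseval's identity give

$$
b^2\|w_Qf\|_W^2\le Cs\sqrt{b/q}\sum_{u=0}^{b+q-2}(1+u/b)^{-1/4}\sum_{v<b}|f(u+v)|^2.
$$

Each $t$ arises from at most $\min(t+1,b)$ pairs $(u,v)$. For these pairs, $1+u/b\ge\max(1,(t+1)/b)$. With $\kappa(a)=\min(a,a^{-1/4})$, we conclude that

$$
\sqrt{nb}\,\|w_Qf\|_W^2\le Cs\sum_{t\in[n]}\kappa\Big(\frac{t+1}b\Big)|f(t)|^2.
$$

The numbers $b_Q$ are comparable to a geometric sequence. So $\sum_Q\kappa((t+1)/b_Q)\le C$ for every $t$, which proves (6). ∎

**Proof of Theorem 1(a).** For $t\in Q$ we have $|f(t)|\le4\|w_Qf\|_W$ and $\rho(t)\asymp(nb_Q)^{-1/2}$. Apply (6). ∎

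## 3. Random sampling

The next lemma uses the entropic descent method of [BIK], together with level sets as in [Bo, HR]. We include a proof of the form we need. Write $\mathbb E_m$ for the average over $m$ independent samples.

**Lemma 7.** Let $\mathcal G$ be the convex hull of $N\ge2$ real functions $\phi_j$, bounded by $1$ in absolute value, on a finite probability space. Let $0<\eta\le1/2$. If

$$
m\ge C_\varepsilon\eta^{-1}\big(\log(1/\eta)\log N+\log(1/\gamma)\big),
$$

then with probability at least $1-\gamma$,

$$
|\mathbb E_mg^2-\mathbb Eg^2|\le\varepsilon\,\mathbb Eg^2+\eta\qquad\text{for all }g\in\mathcal G.
$$

*Proof.* Constants may depend on $\varepsilon$. First fix the sample points $t_1,\dots,t_m$.

*Step 1: approximation.* For a probability vector $p$, write $g_p=\sum_jp_j\phi_j$. Given $g=g_a$, start with $p$ uniform and run phases $k=1,\dots,J$, where $J=\lceil\log_4(1/\eta)\rceil$. Put $\alpha_k=(\varepsilon/20)2^{-k}$.

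In phase $k$, as long as some index $i$ and sign $\varsigma$ satisfy $\varsigma(g-g_p)(t_i)>\alpha_k$, multiply each $p_j$ by $\exp(\varsigma\alpha_k\phi_j(t_i))$ and renormalize. By Hoeffding's lemma, this decreases the relative entropy $\mathrm{KL}(a\|p)$ by

$$
\varsigma\alpha_kg(t_i)-\log\sum_jp_j\exp(\varsigma\alpha_k\phi_j(t_i))\ge\alpha_k^2/2.
$$

If phase $k$ has $n_k$ updates, then $\sum_kn_k\alpha_k^2\le2\log N$. Its final approximant $g^{(k)}$ is within $\alpha_k$ of $g$ at every sample point.

*Step 2: counting.* Updates commute. Therefore $g^{(1)},\dots,g^{(k)}$ are determined by the array counting the updates for each phase, index and sign. Give such an array the weight

$$
\exp(-\ell_k)=2^{-k}(1-\eta)^{2mk}\eta^{n_1+\dots+n_k}.
$$

These weights sum to at most $1$ over all $k$ and all arrays. For the arrays produced by any one $g$,

$$
\sum_k4^{-k}\ell_k\le C\big(1+m\eta+\log N\log(1/\eta)\big)\le Cm\eta. \tag{9}
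$$

*Step 3: random signs.* Let $B_k$ consist of the indices $i$ for which $k$ is the first phase with $|g^{(k)}(t_i)|\ge2^{-k}$. Put $v_i^{(k)}=\mathbf 1_{B_k}(i)\,g^{(k)}(t_i)^2$. This vector is determined by the array, and its entries are at most $9\cdot4^{-k}$.

On $B_k$ we have $|g(t_i)^2-v_i^{(k)}|\le(3\varepsilon/20)v_i^{(k)}$. Outside all the $B_k$ we have $g(t_i)^2\le2\eta$. Thus, for any signs $\sigma_i$,

$$
\sum_i(\sigma_i-\varepsilon)g(t_i)^2\le2m\eta+\sum_k\sum_i(\sigma_i-\varepsilon/2)v_i^{(k)}.
$$

For independent uniform signs and a fixed $v\in[0,\beta]^m$,

$$
\mathbb E_\sigma\exp\Big(\frac\varepsilon\beta\sum_i(\sigma_i-\varepsilon/2)v_i\Big)\le1.
$$

Take a union bound using the weights from Step 2. With probability at least $1-\exp(-u)$, every inner sum above is at most $9\cdot4^{-k}(\ell_k+u)/\varepsilon$. By (9), on this event

$$
Y:=\sup_{g\in\mathcal G}\sum_i(\sigma_i-\varepsilon)g(t_i)^2\le C_1(m\eta+u).
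$$

In particular, $\mathbb E_\sigma\exp(Y/(2C_1))\le2\exp(m\eta/2)$.

*Step 4: symmetrization.* Let

$$
Z_\pm=\sup_g\big[\pm(\mathbb E_m-\mathbb E)g^2-\varepsilon(\mathbb E_m+\mathbb E)g^2\big].
$$

Use Jensen's inequality to replace $\mathbb E$ by the average over an independent sample, and swap the paired sample points at random. After multiplication by $m$, the resulting supremum is bounded by a sum of two variables distributed as $Y$. Cauchy–Schwarz gives

$$
\mathbb E\exp(mZ_\pm/(4C_1))\le2\exp(m\eta/2).
$$

Thus both $Z_\pm$ are at most $8C_1\eta$ with probability at least $1-4\exp(-m\eta)$. On that event,

$$
|\mathbb E_mg^2-\mathbb Eg^2|\le4\varepsilon\,\mathbb Eg^2+16C_1\eta.
$$

Rescaling $\varepsilon$ and $\eta$ finishes the proof. ∎

In dimension $d$, take products of the blocks and windows of Section 2. Put $\rho_Q=\min_Q\rho$.

**Corollary 8.** Let $K\ge1$ and $m\ge C_{\varepsilon,d}K(\log(2K)\log n+\log(1/\gamma))$. With probability at least $1-\gamma$, every $h\in\mathbb C^{[n]^d}$ satisfies

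$$
\big|\|Ah\|^2-\|h\|^2\big|\le\varepsilon\|h\|^2+\frac1K\sum_Q\rho_Q^{-1}\|w_Qh\|_W^2. \tag{10}
$$

*Proof.* Fix $Q$. Define

$$
\phi_k(t)=4^{-d}\sqrt{\rho_Q/\rho(t)}\;e(k\cdot t/n)/w_Q(t)
$$

on $Q$, and set it to zero elsewhere. Then $|\phi_k|\le1$. By (2), the real and imaginary parts of $\mathbf 1_Qh/\sqrt\rho$ belong to

$$
2\cdot32^d\rho_Q^{-1/2}\|w_Qh\|_W\cdot\operatorname{conv}\{\pm\operatorname{Re}\phi_k,\pm\operatorname{Im}\phi_k:k\in[n]^d\}.
$$

Apply Lemma 7 with $\eta=c_d/K$ and failure probability $\gamma/n^d$. Then sum over the blocks. ∎

**Proof of Theorem 1(b).** Here $\rho_Q^{-1}\asymp\sqrt{nb_Q}$. Use (10) with $\varepsilon/2$ in place of $\varepsilon$ and $K=Cs/\varepsilon$, and apply (6). ∎

## 4. Transference and optimal sample complexity

Let $d=1$ and $f\in\mathcal E_s$. Let $X_Q$ be the unitary DFT of $w_Qf$ on its supporting interval of length $M=2b_Q-1$. By (2), $\|X_Q\|_1\le8\sqrt M\|w_Qf\|_W$. Put

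$$
k_Q=\big\lfloor\delta^{-2}s\sqrt{b_Q/n}\big\rfloor.
$$

Geometric summation and Proposition 6 give

$$
\sum_Qk_Q\le C\delta^{-2}s,\qquad
\sum_Q\frac{\|X_Q\|_1^2}{k_Q+1}\le C\delta^2\|f\|^2. \tag{11}
$$

**Proof of Theorem 1(c).** Suppose that $B$ has the RIP of order $\min(2k,M)$ with constant $1/4$, where $k\ge1$. Split $X\in\mathbb C^M$ into groups $X_j$ of $k$ entries in order of decreasing magnitude. Then

$$
\sum_j\|X_j\|\le\|X\|+\|X\|_1/\sqrt k,\qquad
|\langle(B^*B-I)X_i,X_j\rangle|\le\tfrac14\|X_i\|\|X_j\|.
$$

Hence

$$
\big|\|BX\|^2-\|X\|^2\big|\le\tfrac12\|X\|^2+\frac{\|X\|_1^2}{k+1}.
$$

This also holds for $k=0$ and $B=0$.

Apply it to each $X_Q$, with $k=k_Q$ and with $B_Q$ made of rescaled rows of the inverse DFT. The entries of $B_QX_Q$ are weighted values of $f$. By (3), $\sum_Q\|X_Q\|^2\asymp\|f\|^2$. Now sum over $Q$ and use (11), with $\delta$ a sufficiently small absolute constant. ∎

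**Proof of Theorem 2.** Let $\operatorname{tail}_k(X)$ be the distance from $X$ to the $k$-sparse vectors. It satisfies $\operatorname{tail}_k(X)^2\le\|X\|_1^2/(k+1)$.

Fix a block, write $k=k_Q$, and let $Y$ be the unitary DFT of $w_Qy$. If $k=0$, set $\tilde Y=0$. If $k\ge M$, read all $M$ values and set $\tilde Y=Y$.

In the remaining case, index the supporting interval by $[M]$. For uniform $t\in[M]$, the variable $\sqrt M\,w_Q(t)y(t)e(-jt/M)$ has mean $Y_j$ and second moment $\|Y\|^2$. Average $\lceil10k/\delta^2\rceil$ copies, using the same samples for all $j$. Repeat $O(\log n)$ times and take medians of the real and imaginary parts.

By Chebyshev's and Hoeffding's inequalities, with probability $0.99$ every coefficient in every such block is estimated within $a=2\delta\|Y\|/\sqrt k$. Let $\tilde Y$ retain the $k$ largest estimates.

If $T$ is the retained set and $S$ indexes the $k$ largest true coefficients, then $\|Y_{S\setminus T}\|\le\|Y_{T\setminus S}\|+2a\sqrt k$. Thus, in all three cases,

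$$
\|\tilde Y-Y\|\le2\operatorname{tail}_k(Y)+6\delta\|Y\|.
$$

On $Q$, let $\tilde f$ be the inverse DFT of $\tilde Y$ divided by $w_Q$. Then

$$
\|\mathbf 1_Q(\tilde f-f)\|\le C\big(\operatorname{tail}_{k_Q}(X_Q)+\|w_Q\xi\|+\delta\|w_Qf\|\big).
$$

Square, sum, and use (3) and (11). Rescaling $\delta$ gives (1).

The number of samples is $O(\delta^{-2}\log n\sum_Qk_Q)=O(\delta^{-4}s\log n)$. Each repetition in a block needs one FFT, and the lengths $M$ sum to $O(n)$. This gives the running time.

The lower bound is the standard information argument. There is a family of at least $(n/4s)^{s/2}$ subsets of $[n]$, each of size $s$, with pairwise intersections smaller than $s/2$ [FR, Lemma 10.12]. Choose a member $S$ uniformly, choose independent signs $\sigma_j$, and put

$$
f(t)=s^{-1/2}\sum_{j\in S}\sigma_je(jt/n).
$$

Then $\|f\|=\sqrt n$ and $\mathbb E|f(t)|^2=1$. Signals with different supports are more than $\sqrt n$ apart.

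Add independent complex Gaussian noise of variance $\nu^2$, where $4C\nu<1/4$ and $C$ is the constant in (1). With probability at least $15/16$, the noise has norm at most $4\nu\sqrt n$. An algorithm satisfying (1) therefore identifies $S$ with probability greater than $0.9$.

On the other hand, $m$ nonadaptive samples carry at most $m\log(1+\nu^{-2})$ nats of information about $f$. Fano's inequality gives $m=\Omega(s\log(n/s))$. ∎

## 5. Proof of Theorem 3

For a product block $Q$, write $|b|=\prod_ib_i$ and $[b]=\prod_i[b_i]$. We first show that every $h$ satisfies

$$
\|\mathcal Hh\|_F\le C\|h\|,\qquad
\sum_Q|b_Q|^{1/2}\|w_Qh\|_W\le C\|\mathcal Hh\|_*. \tag{12}
$$

The first bound follows from $\sum_{u+v=t}((u+1)(v+1))^{-1/2}\le C$ in each coordinate.

For the second, consider the products of left blocks. Take a singular value decomposition $H(h)=\sum_l\mu_la_lc_l^{\mathsf T}$ with unit vectors $a_l,c_l$. With $r^u=\prod_ir_i^{u_i}$,

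$$
w_Qh=|b|^{-1}\sum_l\mu_l\,(\mathbf 1_{[b]}r^ua_l/\varpi)*(\mathbf 1_{[b]}c_l/\varpi).
$$

Put $E_Q(u)=\mathbf 1_{[b]}(u)\prod_i((u_i+1)/b_i)^{1/4}$. The convolution bound for $\|\cdot\|_W$ gives

$$
|b|^{1/2}\|w_Qh\|_W\le\sum_l\mu_l\|E_Qa_l\|\|E_Qc_l\|.
$$

Geometric summation gives $\sum_QE_Q(u)^2\le C$. By Cauchy–Schwarz, these blocks contribute at most $C\sum_l\mu_l$. The other corners follow by reflection, proving (12).

For the density in Theorem 3, $\rho_Q^{-1}\le C|b_Q|\log^dn$. Let $B\ge4$ be a constant to be chosen. Corollary 8, with $\varepsilon=1/2$ and $K=CB^2s\log^dn$, together with (12) yields

$$
\|h\|\le2\|Ah\|+\frac{\|\mathcal Hh\|_*}{B\sqrt s}\qquad\text{for every }h. \tag{13}
$$

We finish with the usual nuclear norm argument [RFP]. Put $h=f^\sharp-f$, $Y=\mathcal Hh$ and $s'=2^ds$. Let $X_0$ be a best rank-$s'$ approximation to $\mathcal Hf$. Let $Y_2$ be the compression of $Y$ to the orthogonal complements of the row and column spaces of $X_0$, and let $Y_1=Y-Y_2$. Then

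$$
\operatorname{rank}Y_1\le2s',\qquad \|Y_1\|_F\le\|Y\|_F,\qquad \|X_0+Y_2\|_*=\|X_0\|_*+\|Y_2\|_*.
$$

Minimality of $f^\sharp$ implies $\|Y_2\|_*\le\|Y_1\|_*+2\tau(f)$. By (12),

$$
\|Y\|_*\le C_2\sqrt s\,\|h\|+2\tau(f).
$$

Also $\|Ah\|\le2\nu$. Taking $B\ge2C_2$ in (13) proves the error bound.

Finally, let $f\in\mathcal R_s$. The infinite matrix $(f(u+v))_{u,v\in\mathbb N_0^d}$ has rank at most $s$. Each summand of $\mathcal Hf$ is a submatrix of it with rescaled rows and columns. In a reflected coordinate this follows from

$$
n-1-u-v=(q-u)+(n-1-q-v),
$$

where both terms are nonnegative. Hence $\tau(f)=0$. ∎

## 6. Proof of Theorem 4

An $\ell^1$ bound gives only polynomial decay of the approximation error. The next lemma gives exponential decay.

Fix an integer $L\ge1$ and a product block $Q$ with scales $x_1,\dots,x_d$. Put

$$
\beta_i=1+\lfloor x_i/(2L)\rfloor,\qquad a_i=L(\beta_i-1)\le x_i/2.
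$$

Define integer boxes and a new window by

$$
B=\prod_i[\beta_i],\qquad I=Q-\prod_i[0,a_i],\qquad S=Q+\prod_i[-a_i,a_i],
$$

$$
w=\mathbf 1_I*(\mathbf 1_B/|B|)^{*L}.
$$

Then $0\le w\le1$, $w=1$ on $Q$, and $w$ is supported in $S$. In a left coordinate, points of $S$ satisfy $x_i/2<t_i+1\le5x_i/2$. The right coordinates are symmetric. Hence $S\subset[n]^d$, and each point lies in at most $6^d$ of the boxes $S$.

Choose powers of two $M_i\in[4x_i,8x_i)$, and let $M=\prod_iM_i$. Then $M/|B|\le(16L)^d$. The additive map

$$
\iota(t)=t_1+M_1t_2+M_1M_2t_3+\cdots\pmod M
$$

is injective on $S$ and on $B$. We use it to regard a function on either box as a vector in $\mathbb C^M$, padded with zeros.

**Lemma 9.** Let $f\in\mathcal R_s$, let $X$ be the unitary $M$-point DFT of $wf$, and put $k=4s(16L)^d$. Then

$$
\operatorname{tail}_k(X)^2\le4^{-L}k\,\|\mathbf 1_Sf\|^2.
$$

*Proof.* Let $V$ be the span of the translates of $f$. Let $g_1,\dots,g_{s_0}$, with $s_0\le s$, be an orthonormal basis of $V|_B$. For $j\in[M]$, put $\chi_j(t)=e(-j\iota(t)/M)$ and define a function on $B$ by

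$$
p_j=\sum_l\Big(\frac1{|B|}\sum_{u\in B}\chi_j(u)g_l(u)\Big)\overline{g_l}.
$$

Then

$$
\sum_{u\in B}p_j(u)g(u)=\frac1{|B|}\sum_{u\in B}\chi_j(u)g(u)\qquad(g\in V). \tag{14}
$$

Set $\ell_j=|B|\|p_j\|^2$. Cauchy–Schwarz and Parseval's identity give

$$
\|p_j\|_1\le\sqrt{\ell_j},\qquad \sum_j\ell_j=s_0M/|B|\le k/4.
$$

Since $\chi_j$ is a character,

$$
w\chi_j=(\mathbf 1_I\chi_j)*(\mathbf 1_B\chi_j/|B|)^{*L}.
$$

Pair this identity with $f$. Because $V$ is translation invariant, (14) lets us replace the last $L$ factors by $p_j$, one at a time. Thus

$$
\sqrt M\,X_j=\sum_{t\in S}\big((\mathbf 1_I\chi_j)*p_j^{*L}\big)(t)\,f(t).
$$

Young's inequality and $|I|\le M$ give $|X_j|^2\le\ell_j^L\|\mathbf 1_Sf\|^2$.

At most $k$ indices have $\ell_j>1/4$. Over the other indices, $\sum_j\ell_j^L\le4^{1-L}\sum_j\ell_j\le4^{-L}k$. ∎

We use the sparse Fourier transform of Hassanieh, Indyk, Katabi and Price [HIKP] in the following form. Suppose that $M$ is a power of two and that we can query a vector in $\mathbb C^M$ with unitary DFT $Y$. In $O(k\log M\log(M/\delta))$ operations, their algorithm returns a list of coefficients $\tilde Y$ that satisfies, with probability at least $2/3$,

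$$
\|\tilde Y-Y\|\le C\operatorname{tail}_k(Y)+\delta\|Y\|.
$$

When $k$ is at least a constant multiple of $M$, the ordinary FFT suffices.

Take $L=\lceil C_d\log(s/\delta)\rceil$, so that $4^{-L}k\le\delta^2$. For each block, run this algorithm on $wy$ independently $O(\log(n^d/\gamma))$ times. Select an output with the least median distance to all the outputs. If more than half the runs succeed, this selection increases the error bound by at most a factor of three. That event holds for every block with probability at least $1-\gamma$.

On $Q$, define $\tilde f(t)=M^{-1/2}\sum_j\tilde Y_j\overline{\chi_j(t)}$. Lemma 9 gives

$$
\|\mathbf 1_Q(\tilde f-f)\|\le C\big(\|\mathbf 1_S\xi\|+\delta\|\mathbf 1_Sf\|\big).
$$

Square and sum, using the bounded overlap of the boxes $S$. Rescaling $\delta$ gives (1).

It remains to bound the cost of evaluating $w$. Up to translation, each one-dimensional factor has generating function

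$$
\frac{(1-z^{|I_i|})(1-z^{\beta_i})^L}{\beta_i^L(1-z)^{L+1}},
$$

where $I_i$ is the corresponding side of $I$. Each coefficient is a scaled signed sum of $2(L+1)$ products of binomial coefficients, computable in $O(L^2)$ operations. There are $O(\log^dn)$ blocks, so the total cost is as stated. ∎

## 7. Continuous time and uniform sampling

**Corollary 10.** Let $f(t)=\sum_{j\le s}c_je(\theta_jt)$ on $[0,1]$, with real frequencies. Then

$$
|f(t)|^2\le C\min\Big\{s^2,\frac{s}{\sqrt{t(1-t)}}\Big\}\|f\|_{L^2}^2. \tag{15}
$$

Suppose also that $|\theta_j|\le F$ and that $\xi$ is a fixed square-integrable function. The $L^2$ version of (1) can be achieved with probability $0.9$ in either of two ways:

- with $O_\delta(s\log(2s+F))$ nonadaptive samples;
- with $O(s\log^{O(1)}((2s+F)/\delta))$ samples and arithmetic operations.

For $F\ge s^2$, the first bound matches the lower bound $\Omega(s\log F)$ of [CKPS] (see also [CCSW]). Inequality (15) is sharp up to its constant at every $t$. Indeed, polynomials of degree less than $s$ are limits of such sums, and (15) is the classical order of their reproducing kernel on the diagonal.

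*Proof.* The second bound in (15) follows from Theorem 1(a), applied to $(f(j/n))_{j\in[n]}$ as $n\to\infty$. The first is Erdélyi's inequality $\|f\|_\infty\le(\pi s/2)\|f\|_{L^2[0,1]}$ [Er, Theorem 2.3].

Let $\partial$ denote differentiation on the span of the exponentials. In their Gram–Schmidt basis it is triangular, with diagonal entries $2\pi i\theta_j$. The operator $\partial+\partial^*$ has quadratic form $|g(1)|^2-|g(0)|^2$. It therefore has rank at most two and norm at most $\pi^2s^2/4$. The strictly triangular part of $\partial$ consequently has Frobenius norm at most $3s^2$. Hence

$$
\|f'\|_{L^2}\le(2\pi F+3s^2)\|f\|_{L^2}.
$$

Take $n=\lceil(2\pi F+3s^2)/\delta\rceil$ and choose $U$ uniformly in $[0,1)$. The step function with value $f((j+U)/n)$ on $[j/n,(j+1)/n)$ is within $\|f'\|_{L^2}/n\le\delta\|f\|_{L^2}$ of $f$. By Markov's inequality, with probability $0.99$,

$$
n^{-1}\sum_j|\xi((j+U)/n)|^2\le100\|\xi\|_{L^2}^2.
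$$

Apply Theorem 2 or Theorem 4 on this grid, extend the output as a step function, and rescale $\delta$. ∎

The last proposition disproves the conjecture of [KNW] in its original setting of uniform sampling. It adapts the familiar concentration of polynomials near an endpoint.

**Proposition 11.** Let $D$ be the Fourier frame with $N=2n$, and let $s\le\sqrt n$. Then $\eta_D\ge c\sqrt s$. With $m\le cs^2$ uniform samples, the $D$-RIP of order $s$ with constant $1/2$ fails with probability at least $1/2$.

*Proof.* Put $k=\lceil s/2\rceil$. Define a polynomial $\Phi$ of degree $k-1$ by

$$
\Phi(\sin^2\alpha)=\Big(\frac{\sin k\alpha}{k\sin\alpha}\Big)^2.
$$

Then $f(t)=\Phi(\sin(\pi t/n))$ uses at most $2k-1\le s$ columns of $D$.

On $[0,1]$ we have $0\le\Phi(x)\le\min(1,1/(k^2x))$, and $\Phi(x)\ge4/\pi^2$ for $x\le k^{-2}$. Thus $\|f\|^2\asymp n/s^2$. Since $f=DD^*f$, we have $1=f(0)\le N^{-1/2}\|D^*f\|_1$. This gives $\eta_D\ge c\sqrt s$.

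For $B\ge1$, the points farther than $Bn/s^2$ from both endpoints carry at most a fraction $C/B$ of the energy. Fix $B$ large. By Markov's inequality, the samples at those points contribute less than $\|f\|^2/2$ to $\|Af\|^2$ with probability at least $3/4$. If $c$ is small enough, then with probability at least $3/4$ there are no other samples. ∎
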